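# Online matching with stochastic rewards lies strictly between 1/2 and 1 − 1/e

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no online algorithm is $(1-1/e)$-competitive for online matching with stochastic rewards against the optimal offline policy. This holds even with unit weights, vanishing probabilities, and an offline policy that must follow the arrival order. It implies the conjecture of Liang, Tang, Xu, Zhang and Zhou that small-bid AdWords with unknown budgets has no $(1-1/e)$-competitive algorithm. We also give an $(8/15-\varepsilon)$-competitive algorithm against the standard linear program, for arbitrary probabilities and vertex weights. The best previous guarantee against that benchmark was $1/2$.

## 1. Introduction

In online matching with stochastic rewards [MP], a set $U$ of offline vertices with weights $w_u\ge 0$ is known in advance. Each arrival $v$ reveals probabilities $p_{uv}\in[0,1]$. The algorithm may *probe* one available vertex $u$. The probe succeeds independently with probability $p_{uv}$. On success the algorithm earns $w_u$, and $u$ is *consumed* and becomes unavailable. The adversary is oblivious.

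There are three standard benchmarks.

- The *clairvoyant* benchmark $\mathrm{OPT}$ is the value of the best policy that knows the instance, does not know future outcomes, and treats arrivals in the given order.
- The *adaptive offline* benchmark may also choose the order.
- The *LP* benchmark is
$$\mathrm{LP}=\max\Big\{\sum_{u,v}w_up_{uv}x_{uv}\ :\ \sum_v p_{uv}x_{uv}\le1,\ \ \sum_u x_{uv}\le 1,\ \ x\ge0\Big\}.$$

Each benchmark is at most the next.

### Previous results

**Against the LP.** Greedy is $1/2$-competitive [GNR, MWZ]. For vanishing probabilities this was improved to $0.534$ in the unweighted case [MWZ], and then to $0.572$ [HZ]. Nothing above $1/2$ was known for arbitrary probabilities.

Upper bounds below $1-1/e$ are known against the LP [MP], but they reflect the looseness of the LP. They use identical probabilities, for which $1-1/e$ is achievable against offline policies [GU].

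**Against offline policies.** The ratio $1-1/e$ is achievable whenever $p_{uv}=p_up_v$ on edges [GU]. For unit weights and vanishing probabilities, $0.611$ is achievable against $\mathrm{OPT}$ [HJS+].

Udwani [U2] recently beat $1/2$ for arbitrary probabilities against the adaptive offline benchmark. He obtains $0.5915$ with unit weights and $0.5314$ with general weights. He also shows that Perturbed Greedy falls short of $1-1/e$ with weights. The best upper bound valid for all algorithms remained $1-1/e$ [KVV, AS].

**AdWords with unknown budgets.** Here an advertiser pays the smaller of its budget and its total bid on the arrivals it receives. The budget is revealed only when it is exhausted. With small bids, the ratio $0.522$ is achievable [U1], compared with $1-1/e$ for known budgets [MSVV]. Liang et al. [LTXZZ] proved that Perturbed Ranking cannot reach $1-1/e$, and conjectured that no algorithm can.

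Panigrahi and Zhang [PZ] recently proved an upper bound below $1-1/e$ for known budgets and *large* bids. That result concerns integrality and does not apply to small bids or fractional allocation.

### New results

**Theorem 1.** *There is an absolute constant $\delta>0$ with the following property. For arbitrarily large $N$ and every $p\in\{1/2,1/3,\dots\}$, there is a distribution over unit-weight instances, with $N$ offline vertices and all probabilities at most $p$, such that*
$$\mathbb E\,\mathrm{OPT}\ge(1-\delta)N,\qquad \mathbb E\,\mathrm{ALG}\le(1-1/e-2\delta)N$$
*for every randomized online algorithm. Hence no algorithm has competitive ratio above $1-1/e-\delta$ against any of the three benchmarks.*

**Theorem 2.** *No randomized algorithm for AdWords with unknown budgets has competitive ratio above $1-1/e-\delta$. This holds for arbitrarily small bid-to-budget ratios. It holds even if the algorithm may allocate fractionally and may query the marginal revenue of the current arrival for every advertiser.*

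**Theorem 3.** *For every integer $k\ge2$, there is an online algorithm, running in time polynomial in $k$ and the input size, with*
$$\mathbb E\,\mathrm{ALG}\ge\Big(1-\frac1k\Big)\frac8{15}\,\mathrm{LP}$$
*for arbitrary probabilities and weights.*

Since $8/15>0.5333$, Theorem 3 also improves the weighted guarantee of [U2], against a stronger benchmark. It does not improve the unweighted guarantee of [U2] against offline policies. Our $\delta$ is extremely small and is not optimized. The exact optimal ratios remain open.

### The role of imbalance

Our hard instance has a parallel in the work of Barrientos, Freund and Saban [BFS]. They treat the demand-to-supply ratio $\kappa$ as a parameter and analyze upper-triangular instances of every imbalance. They observe that an upstream decision must be priced by its effect on the downstream imbalance.

In our hard instance the algorithm itself makes such a decision. It can divert demand from an undersupplied market, but each diversion reduces the imbalance and makes further diversions more costly. The offline policy gains more from diversion than the algorithm does, and the adversary collects the difference through a later oversupplied market.

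For Theorem 3, recall that outcome-oblivious algorithms achieve $\kappa/(1+\kappa)$ in $\kappa$-undersupplied markets with identical probabilities [BFS]. We recycle the arrivals that such an algorithm would waste, and these act as extra demand.

The proofs below are self-contained.

## 2. The upper bound

We use only the following property of an algorithm.

> **(★)** There are random variables $x_{uv}\ge0$ with $\sum_u x_{uv}\le1$, and $x_{uv}=0$ if $u$ was consumed before $v$. Given the history up to the arrival of $v$, the probability that $v$ consumes $u$ is $p_{uv}$ times the conditional expectation of $x_{uv}$.

For stochastic rewards, $x_{uv}$ is the indicator that $v$ probes $u$.

### 2.1 Rounds

For integers $k$ and $\mu$, a *$(k,\mu)$-round* on a set $W$ of offline vertices has two steps.

1. There are $\mu/p$ arrivals, each with probability $p$ to every vertex of $W$.
2. A uniformly random $k$-subset of $W$, chosen with fresh randomness, is *retired*, that is, removed from $W$.

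The imbalance of the round is $\mu/k$. A sequence of balanced rounds is the triangular instance of [KVV].

**Lemma 4.** *Consider successive rounds on $W_1\supset W_2\supset\cdots$. Let $X$ be the initial available fraction of $W_1$, and let $Z_j$ be the number of vertices of $W_j$ consumed in round $j$. After round $i$, the set just retired and the set $W_{i+1}$ (if nonempty) both have expected available fraction*
$$\mathbb E X-\sum_{j\le i}\frac{\mathbb E Z_j}{|W_j|}.$$
*The same holds conditionally on any earlier history.*

*Proof.* The arrivals of round $j$ lower the available fraction of $W_j$ by $Z_j/|W_j|$. A uniformly random subset and its complement both inherit that fraction in expectation. ∎

By (★), $\mathbb EZ_j\le\mu$ in a $(k,\mu)$-round.

Let $Q$ be a multiple of an integer $b$, and let $x\in(0,1)$. To *prepare $Q$ vertices at level $x$*, take $Q'=b\lfloor Qe^{1-x}/b\rfloor$ previously untouched vertices and run $(b,b)$-rounds until $Q$ remain. Put
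$$\psi(x)=e^{-x}-1+x,\qquad\text{so that }\ \psi(x)\le x^2/2 .$$

**Lemma 5.** *Conditionally on any earlier history, the prepared vertices have expected available fraction at least $x$. The expected number of vertices retired while available is at least $Q'/e-Q\psi(x)-O(b)$.*

*Proof.* We have $b/|W_j|\le\ln(|W_j|/|W_{j+1}|)$. So the fraction in Lemma 4 is at least $1-\ln(Q'/|W_{i+1}|)$, which is at least $x$. Summing over the retired sets gives at least
$$\int_Q^{Q'}\Big(1-\ln\frac{Q'}y\Big)dy-O(b)=Q\ln\frac{Q'}Q-O(b)=Q(1-x)-O(b).$$
Finally, $Q(1-x)=Qe^{-x}-Q\psi(x)\ge Q'/e-Q\psi(x)$. ∎

### 2.2 The instance

Fix the constants
$$g=\frac1{20},\quad r=-\ln(1-g),\quad M=\frac1{500},\quad K=\frac{1-g/2}{g}=19.5,\quad \sigma=1-e^{-KM}.$$
Let $m$ be a large multiple of $4$, to be fixed later, and set
$$n=250m^4,\qquad a=\frac{3m^2}{4n},\qquad \mu=m+\lceil m^{3/4}\rceil,\qquad c_j=\frac{Km(m-j+1)}{n}\quad(1\le j\le m).$$
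Then $c_j\le1$, and
$$\frac{m^4}{2n}=M,\qquad n\psi(a)\le\frac{9M}{16},\qquad \mu\sum_jc_j\ge KM. \tag{1}$$

Let $b$ be a multiple of $40$ that tends to infinity after $m$ is fixed, and put $h=b^2$. Constants in $O(\cdot)$ may depend on $m$, but not on $b$, $p$ or the algorithm.

The instance has five phases. All probabilities not mentioned are zero.

1. Prepare $h$ vertices at level $r$. Call them *hubs*.
2. Prepare $hn$ further vertices at level $a$. Then partition them uniformly at random into *pools* $P_u$ of size $n$, one for each hub $u$.
3. For each hub $u$ in turn, run $m$ successive $(m,\mu)$-rounds on $P_u$. Every arrival of the $j$-th round also has probability $c_jp$ to $u$. Let $R_u\subset P_u$ be the set of $m^2$ vertices retired in these rounds.
4. Run $b$ rounds on the hubs. The first $gb/2$ are $(b,\lceil(1-\sigma)b\rceil)$-rounds, and the rest are $(b,b)$-rounds. A hub retired in the first $gb/2$ rounds is called *early*.
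5. Give $b/p$ private arrivals, each of probability $p$, to every vertex of $P_u\setminus R_u$ for every hub $u$. Do the same for every vertex of $R_u$ for every early hub $u$.

The total number $N$ of offline vertices does not depend on $p$, and
$$h(n+1)\le N\le e\,h(n+1).$$

In Phase 3, a pool with about $\frac34m^2$ available vertices faces demand about $m^2$, so it is undersupplied from the algorithm's point of view. The first rounds of Phase 4 are oversupplied. A side vertex with decreasing bids also appears in the instances of [LTXZZ] against Perturbed Ranking.

### 2.3 The offline policy

**Lemma 6.** $\mathbb E\,\mathrm{OPT}\ge N-hm^2e^{-\sqrt m/4}-O(b^{3/2})$.

*Proof.* Fix all random choices of the instance. In each round the policy probes available vertices that are about to be retired. There is one exception: in Phase 3, if $u$ is early, it uses the arrivals of $P_u$ only to probe $u$. In Phase 5 it probes whenever it can.

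Phases 1, 2 and 4 have $O(b)$ rounds in total. Such a round leaves $(A-S)^+$ of its targets unconsumed. Here $A$ is the number of targets available when the round starts, and $S$ is an independent binomial variable with mean $b$ or $\lceil(1-\sigma)b\rceil$.

In a balanced round, $A=b$. In one of the first $gb/2$ rounds of Phase 4, $A$ is binomial with $b$ trials and parameter
$$\prod_j(1-c_jp)^{\mu/p}\le e^{-KM}=1-\sigma,$$
by (1). In both cases $\mathbb EA\le\mathbb ES$ and both variances are at most $b$. Hence $\mathbb E(A-S)^+\le\sqrt{2b}$, and these rounds lose $O(b^{3/2})$ in total.

Next consider a Phase 3 round of a hub that is not early. By the Chernoff bound, it fails to consume all $m$ targets with probability at most $e^{-(\mu-m)^2/(2\mu)}\le e^{-\sqrt m/4}$. There are at most $hm$ such rounds.

Every other vertex is served in Phase 5, which loses at most $hne^{-b}=O(1)$. ∎

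### 2.4 Online algorithms

For $1\le i\le4$, let $L_i$ be the expected number of vertices that are retired in Phase $i$ and never consumed. Then $\mathbb E\,\mathrm{ALG}\le N-\sum_iL_i$. Lemma 5 and (1) give
$$L_1+L_2\ge \frac Ne-h\psi(r)-\frac{9M}{16}h-O(b). \tag{2}$$

Let $\rho$ be the expected fraction of hubs available after Phase 1. By Lemma 5, $\rho\ge r$. Let $z$ be the expected fraction of hubs consumed in Phase 3.

**Lemma 7.** *There are numbers $\varepsilon_m\ge0$, depending only on $m$ and tending to $0$, such that*
$$\frac{L_3}{h}\ge\Big(1-\frac g2\Big)\frac{M(9-\rho)}{16}+gz-\varepsilon_m .$$

*Proof.* Fix a hub $u$ and condition on the history through Phase 1. This determines the indicator $A_u$ that $u$ is available at that time. By Lemma 5 and the random partition, $P_u$ has conditional expected available fraction at least $a$ when its rounds begin.

Let $y_j$ be the conditional expectation of $p\sum_vx_{uv}$, where $v$ ranges over the $j$-th round on $P_u$. By (★), that round consumes $u$ with probability $c_jy_j$. It consumes at most $\mu-y_j$ pool vertices in expectation.

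The current set always has size between $n-m^2$ and $n$. Count only the first $I$ retired sets. By Lemma 4, the conditional expected number of available vertices in $R_u$ after Phase 3 is at least
$$m\sum_{i=1}^I\Big(a-\frac{i\mu}{n-m^2}\Big)+\frac mn\sum_{j=1}^I(I-j+1)\,y_j. \tag{3}$$
For $I=\theta m$ with $\theta\in\{3/4,1\}$, the first term of (3) tends to $M(\frac32\theta-\theta^2)$ as $m\to\infty$. We choose $\theta$ according to $A_u$.

- If $A_u=0$, then every $y_j=0$. Take $\theta=3/4$. The limit is $9M/16$.
- If $A_u=1$, take $\theta=1$. The limit is $8M/16$, and the second term of (3) equals $\sum_jc_jy_j/K$.

In both cases (3) is at least
$$\frac{M(9-A_u)}{16}+\frac1K\sum_jc_jy_j-\varepsilon_m .$$
Taking expectations and averaging over the hubs gives $M(9-\rho)/16+z/K-\varepsilon_m$.

A hub is not early with probability $1-g/2$, independently of the history through Phase 3. In that case $R_u$ receives no further edges. Multiply by $1-g/2$ and use $(1-g/2)/K=g$. ∎

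**Lemma 8.**
$$\frac{L_4}h\ge\psi(r)+g(\rho-r)-gz+\frac{3\sigma g^2}8-O(1/b).$$

*Proof.* Phase 4 starts with expected available fraction $\rho-z$. In round $j$ the current set has size $b(b-j+1)$. By Lemma 4, the set retired in round $i\le gb$ has expected available fraction at least
$$\rho-z+\ln(1-i/b)+\sigma\min\{i/b,\ g/2\}-O(1/b).$$
Retired hubs receive no further edges. Summing over $i\le gb$ gives
$$\frac{L_4}h\ge\int_0^g\big(\rho-z+\ln(1-x)+\sigma\min\{x,g/2\}\big)\,dx-O(1/b).$$
The integral equals $g(\rho-z)+(1-g)r-g+3\sigma g^2/8$. The claim follows because $\psi(r)=r-g$. ∎

**Proof of Theorem 1.** Add (2) and Lemmas 7 and 8. The terms in $z$ cancel, so the bound does not depend on how the algorithm uses the hub edges. The coefficient of $\rho$ is $g-(1-g/2)M/16>0$, so we may replace $\rho$ by $r$. We obtain
$$\frac1h\Big(\sum_iL_i-\frac Ne\Big)\ge\frac{3\sigma g^2}8-\frac{9gM}{32}-\Big(1-\frac g2\Big)\frac{rM}{16}-\varepsilon_m-O(1/b).$$
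Here $\sigma=1-e^{-0.039}>0.0382$ and $r<0.0513$. The first three terms on the right therefore total more than
$$(35.81-28.13-6.26)\cdot10^{-6}>1.4\cdot10^{-6}.$$

Fix $m$ so that $\varepsilon_m\le10^{-7}$ and $m^2e^{-\sqrt m/4}\le10^{-8}$. For all large $b$, this bound and Lemma 6 give
$$\mathbb E\,\mathrm{ALG}\le(1-1/e)N-10^{-6}h,\qquad \mathbb E\,\mathrm{OPT}\ge N-10^{-7}h .$$
Since $h(n+1)\le N\le e\,h(n+1)$, both inequalities of the theorem hold with $\delta=10^{-7}/(n+1)$.

Finally,
$$1-1/e-2\delta<(1-\delta)(1-1/e-\delta). \tag{4}$$
So every algorithm has ratio below $1-1/e-\delta$ on some instance in the support. ∎

## 3. Unknown budgets

We use the known correspondence between stochastic rewards and exponential budgets [MP, U1].

**Proof of Theorem 2.** Draw an instance from Section 2.2. Let advertiser $u$ bid $p_{uv}$ on arrival $v$. Give it the budget $\theta_u+\sqrt p$, where the $\theta_u$ are independent exponential variables of mean $1$. Every bid is at most $\sqrt p$ times the bidder's budget.

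*The online algorithm.* Call $u$ consumed once its spending reaches $\theta_u$. Until then its remaining budget exceeds every bid, so marginal queries reveal nothing about $\theta_u$. We reveal $\theta_u$ when $u$ is consumed, which can only help the algorithm. Let $x_{uv}$ be the fraction of $v$ given to $u$ before $u$ is consumed.

Given the history, the residual $\xi$ of $\theta_u$ for an unconsumed $u$ is exponential with mean $1$ and independent of the other residuals. Fix all randomness except $\xi$. Let $y$ be the amount that $u$ would spend on $v$ if it were not consumed during $v$. Then $p_{uv}x_{uv}=\min\{y,\xi\}$, and $v$ consumes $u$ exactly when $\xi\le y$. Since
$$\mathbb E\min\{y,\xi\}=1-e^{-y}=\Pr[\xi\le y],$$
property (★) holds.

The same identity shows that the expected revenue collected before consumption equals the expected number of consumed advertisers. By Section 2.4, the total expected revenue is at most $(1-1/e-2\delta+\sqrt p)N$.

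*The offline optimum.* First replace the bids by $-\ln(1-p_{uv})$ and the budgets by $\theta_u$. Run the clairvoyant policy, treating exhaustion as success. Each probe succeeds with probability $p_{uv}$ and earns $p_{uv}$ in expectation. So the expected revenue is $\mathrm{OPT}$.

The true bids are at least $1-p$ times these bids, and the true budgets are larger. The expected offline optimum is therefore at least $(1-p)(1-\delta)N$. By (4), the ratio is below $1-1/e-\delta$ for all small $p$. ∎

## 4. Beating 1/2 against the LP

Notation in this section is independent of Sections 2 and 3. We may assume $|U|\ge2$.

### 4.1 Removing large probabilities

Replace each arrival $v$ by $k$ consecutive *steps* $j$, each with probabilities $\epsilon_{uj}=p_{uv}/k$. A *schedule* assigns to each step a first choice $a_j$ and a second choice $b_j\ne a_j$. These depend only on the input seen so far, and not on outcomes. The *virtual process* probes $a_j$ if it is available, and otherwise probes $b_j$ if it is available.

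First and second choices were used for vanishing probabilities in [MWZ]. We show that every schedule transfers to arbitrary probabilities with no loss.

**The real algorithm.** When $v$ arrives, simulate its $k$ virtual steps with fresh coins, starting from the actual available set. Pick one of the $k$ steps uniformly at random. Probe the vertex, if any, that the simulation probed in that step. Then discard the simulation.

**Lemma 9.** *After every arrival and for every $T\subseteq U$, the probability that all of $T$ is available is no larger under the real algorithm than under the virtual process.*

*Proof.* Let $f_T(A)=\mathbf 1[T\subseteq A]$, and start both processes from an available set $A$. The real algorithm consumes $u$ at $v$ with probability
$$\sum_j\frac{p_{uv}}k\Pr[\text{the simulation probes $u$ in step $j$}].$$
This equals the probability that the $k$ virtual steps consume $u$. The real consumption events are mutually exclusive. By the union bound for the virtual ones, the next available set $A'$ satisfies
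$$\mathbb E_{\rm real}[f_T(A')\mid A]\le\mathbb E_{\rm virtual}[f_T(A')\mid A]. \tag{5}$$

For one virtual step with choices $(a,b)$, the conditional expectation of $f_T$ after the step is
$$\begin{cases}(1-\epsilon_{aj})f_T&\text{if }a\in T,\\ (1-\epsilon_{bj})f_T+\epsilon_{bj}f_{T\cup\{a\}}&\text{if }a\notin T,\ b\in T,\\ f_T&\text{otherwise.}\end{cases}$$
Hence the right side of (5) is a nonnegative combination of the functions $f_{T'}(A)$, with coefficients independent of $A$. The lemma follows by induction on arrivals, for all $T$ simultaneously. ∎

Tracking the survival of all subsets follows the analysis of online correlated selection in [GHH+].

### 4.2 A bound on availability

Give each step $j$ two independent coins, with success probabilities $\epsilon_{a_jj}$ and $\epsilon_{b_jj}$. They determine the outcome of a probe of the first or second choice.

- A vertex $a$ is *hit* in step $j$ if $a=a_j$ and the first coin succeeds.
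- A vertex $u$ is *reached through $a$* in step $j$ if $(a_j,b_j)=(a,u)$, the vertex $a$ was hit in an earlier step, and the second coin succeeds.

A vertex that has been hit or reached is unavailable in the virtual process.

Let $r_u$ be the probability that $u$ has not yet been hit. Let $Q_{au}$ be the probability that $u$ has not yet been reached through $a$. For fixed $u$, these events depend on disjoint sets of coins. So $u$ is available with probability at most
$$q_u=r_us_u,\qquad\text{where }\ s_u=\prod_{a\ne u}Q_{au}.$$

All these quantities start at $1$ and never increase. If $a$ has not been hit, nothing has been reached through it, so $Q_{au}\ge r_a>0$. It also follows that a step with choices $(a,b)$ makes the simultaneous updates
$$r_a\leftarrow(1-\epsilon_{aj})r_a,\qquad Q_{ab}\leftarrow Q_{ab}-\epsilon_{bj}(Q_{ab}-r_a).$$
Write $\bar q_u,\bar r_u,\bar s_u$ for the final values. By Lemma 9,
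$$\mathbb E\,\mathrm{ALG}\ge\sum_uw_u(1-\bar q_u). \tag{6}$$

### 4.3 The schedule

Put $\Gamma=8/15$ and $c=6.6/15$. For $r\in[0,1]$, let $t=\min\{1-r,1/2\}$ and define
$$D(r)=\frac{8+t-3.2t^5}{15},\qquad \pi(r)=\frac{8-2t-16t^4+19.2t^5}{15},\qquad \lambda(r)=\frac{8+t+1.1t^2}{15}.$$

**In step $j$**, choose $a=a_j$ to maximize $\epsilon_{aj}w_aq_a\lambda(r_a)$. Then choose $b_j$ to maximize
$$\epsilon_{uj}w_uq_u\,(1-r_a/Q_{au})$$
over $u\ne a$. Call this maximum $G_j$. It equals the decrease of $w_{b_j}q_{b_j}$ in the step.

**Lemma 10.** *On $[0,1]$ the following hold.*

1. *$r(1-D(r))=\int_0^r\pi(x)\,dx$, $\ 1-D\ge c$, and $D(1)=\lambda(1)=\Gamma$.*
2. *$\frac34\lambda\le c\le\pi\le\lambda$. The functions $\pi(r)$ and $r\lambda(r)$ are nondecreasing, and $\pi$ is $c$-Lipschitz.*
3. *$\dfrac{\pi(r)}{\lambda(r)}+\dfrac34\cdot\dfrac{1-r}{1+r}\ge1$.*
4. *$\lambda\ln(\lambda/\pi)-\lambda+\pi\le\lambda-D$.*

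*Proof.* At $t=1/2$, the values of $15D$, $15\pi$ and $15\lambda$ are $8.4$, $6.6$ and $8.775$. On $[0,1/2]$, their derivatives in $t$ lie in $[0,1]$, $[-4,-2]$ and $[1,2.1]$ respectively. Parts 1 and 2 follow from these facts and direct differentiation of $r(1-D(r))$ and $r\lambda(r)$.

Since $16t-19.2t^2\le10/3$, we have
$$15(\lambda-\pi)\le tE,\qquad\text{where }\ E=3+1.1t+\tfrac{10}3t^2 .$$

For part 3, note that $(1-r)/(1+r)\ge t/(2-t)$. So it suffices to show that
$$\tfrac34(8+t+1.1t^2)-(2-t)E=\tfrac{t}{120}\,(186-569t+400t^2)$$
is nonnegative. The quadratic factor decreases on $[0,1/2]$ and equals $1.5$ at $t=1/2$.

For part 4, use $x\ln x-x+1\le(x-1)^2/2$ for $x\ge1$. The left side is then at most
$$\frac{(\lambda-\pi)^2}{2\pi}\le \frac{t^2E^2}{15\cdot13.2}.$$
The right side equals $t^2(1.1+3.2t^3)/15$, so we need $E^2\le14.52+42.24t^3$. For $t\le1/2$,
$$E^2=9+6.6t+21.21t^2+\tfrac{22}3t^3+\tfrac{100}9t^4\le12.3+22t^2+13t^3 .$$
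Also $22t^2-29t^3\le1.875$ on $[0,1/2]$. Hence $E^2\le14.175+42t^3$. ∎

### 4.4 Analysis

In step $j$, with $a=a_j$ and all values taken just before the step, define
$$P_j=w_as_a\int_{(1-\epsilon_{aj})r_a}^{r_a}\pi(x)\,dx,\qquad \beta_j=P_j+\frac{cG_j}{1+r_a}.$$
Give the vertex $b_j$ a *credit* of $cG_jr_a/(1+r_a)$. Let $C_u$ be the total credit of $u$, and put
$$\alpha_u=w_u\big(\Gamma-\bar q_uD(\bar r_u)\big)+C_u,\qquad B_u=w_u\bar q_u\lambda(\bar r_u).$$

Consider the potential $\sum_uw_uq_u(1-D(r_u))$. It starts at $(1-\Gamma)\sum_uw_u$. By Lemma 10(1), it drops by at least $P_j+cG_j$ in step $j$. This amount equals $\beta_j$ plus the credit given in that step. Summing over steps and using (6) gives
$$\mathbb E\,\mathrm{ALG}\ge\sum_u\alpha_u+\sum_j\beta_j. \tag{7}$$

By Lemma 10(2), the quantity $w_uq_u\lambda(r_u)$ never increases. So at all times
$$B_u\le w_uq_u\lambda(r_u)\le\Gamma w_u. \tag{8}$$

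**Lemma 11.** *If $u\ne a_j$, then $\beta_j+\epsilon_{uj}C_u\ge(1-1/k)\,\epsilon_{uj}B_u$.*

*Proof.* Use the values just before step $j$. Write $a=a_j$ and $H=\epsilon_{uj}w_uq_u\lambda(r_u)$.

By Lemma 10(2), $\pi((1-\epsilon_{aj})r_a)\ge(1-1/k)\pi(r_a)$. The choice of $a$ then gives
$$P_j\ge\Big(1-\frac1k\Big)\frac{\pi(r_a)}{\lambda(r_a)}\,H. \tag{9}$$

Each earlier step $i$ with choices $(a,u)$ lowered $Q_{au}$ by some $\Delta_i$. It had $G_i=w_u(q_u/Q_{au})\Delta_i$, evaluated at that step. The $\Delta_i$ sum to $1-Q_{au}$. Both $q_u/Q_{au}$ and $r_a/(1+r_a)$ are nonincreasing in time. Hence
$$C_u\ge c\,\frac{r_a}{1+r_a}\,w_uq_u\,\frac{1-Q_{au}}{Q_{au}}.$$

The choice of $b_j$ gives $G_j\ge\epsilon_{uj}w_uq_u(1-r_a/Q_{au})$. When we combine the two bounds, $Q_{au}$ cancels:
$$\frac{cG_j}{1+r_a}+\epsilon_{uj}C_u\ \ge\ c\,\epsilon_{uj}w_uq_u\,\frac{1-r_a}{1+r_a}\ \ge\ \frac34\cdot\frac{1-r_a}{1+r_a}\,H .$$
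Add (9), and apply Lemma 10(3) and (8). ∎

**Lemma 12.** *For every $u$,*
$$\sum_{j:\,a_j=u}(\epsilon_{uj}B_u-\beta_j)^+\le B_u-w_u\bar q_uD(\bar r_u).$$

*Proof.* Write $\lambda$ and $\pi$ for the values at $\bar r_u$. Each step with $a_j=u$ moves $r_u$ across an interval $I_j\subseteq[\bar r_u,1]$. These intervals have disjoint interiors. We have
$$\epsilon_{uj}\le\int_{I_j}\frac{dx}x,\qquad \beta_j\ge P_j\ge w_u\bar s_u\,\pi\,|I_j| .$$
So the sum is at most
$$w_u\bar s_u\int_{\bar r_u}^\infty\Big(\frac{\bar r_u\lambda}{x}-\pi\Big)^+dx=w_u\bar q_u\Big(\lambda\ln\frac\lambda\pi-\lambda+\pi\Big).$$
Now apply Lemma 10(4). ∎

**Proof of Theorem 3.** Let $x$ be an optimal LP solution, and set $x_{uj}=x_{uv}$ for each step $j$ of $v$. Then $\sum_ux_{uj}\le1$, and
$$Z_u:=\sum_j\epsilon_{uj}x_{uj}=\sum_vp_{uv}x_{uv}\le1 .$$
Lemmas 11 and 12 give
$$\sum_jx_{uj}\beta_j\ge\Big(1-\frac1k\Big)Z_uB_u-Z_uC_u-B_u+w_u\bar q_uD(\bar r_u).$$
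Add $\alpha_u$ and use $Z_u\le1$, $C_u\ge0$ and (8):
$$\alpha_u+\sum_jx_{uj}\beta_j\ \ge\ \Gamma w_u-B_u+\Big(1-\frac1k\Big)Z_uB_u\ \ge\ \Big(1-\frac1k\Big)\Gamma w_uZ_u .$$
Sum over $u$. Since $\beta_j\ge0$ and $\sum_ux_{uj}\le1$, inequality (7) yields $\mathbb E\,\mathrm{ALG}\ge(1-1/k)\,\Gamma\cdot\mathrm{LP}$.

Each arrival requires $O(k|U|)$ arithmetic operations. ∎
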